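\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathsf}
\newcommand{\Dir}{\mathfrak D}

\title[The $5/3$-stable heat mode]{The $5/3$-stable heat mode of the exponential chain with exchange noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equilibrium fluctuations of the chain with exponential interactions and exchange noise on a ring of $n$ sites, with a Hamiltonian part of strength $n^{-\kappa}$. For every $0<\kappa<1/3$, in the time scale $n^{\kappa+5/3}$, the heat mode converges to an Ornstein--Uhlenbeck process whose drift is a totally skewed $5/3$-stable generator with an explicit coefficient. For $\kappa=0$ its dynamical exponent is $5/3$. We also prove, for all $\kappa\ge0$, the conjecture of Ahmed, Bernardin, Gon\c calves and Simon that the sound mode is frozen in the time scales $n^a$ with $a<\min(2,\kappa+3/2)$, and we extend their joint limit theorem to these scales.
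\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One-dimensional chains with several conservation laws transport the conserved quantities anomalously. Nonlinear fluctuating hydrodynamics \cite{vB,Sp,SS} predicts that, generically, a sound mode lies in the KPZ class, with dynamical exponent $3/2$. The heat mode is driven by the square of the sound mode. With a single sound mode, it should obey an equation of the form
\[
\partial_t\mc H=-\mf a\,\mf L^\dagger\mc H+\text{noise},
\]
where $-\mf L$ generates a totally skewed stable process of index $5/3$.

The chain with exponential interactions and exchange noise \cite{BS,BG} is a basic model for this prediction. Ahmed, Bernardin, Gon\c calves and Simon \cite{ABGS} multiply its Hamiltonian part by $\alpha n^{-\kappa}$ and speed time up by $n^a$. They obtain:
\begin{itemize}
\item the joint limit of the two conserved fields for $a\le\min(2,\kappa+1)$;
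\item Ornstein--Uhlenbeck and stochastic Burgers limits of the sound mode for $a=2$, $\kappa\ge1/2$;
\item the triviality of the sound mode for $a<\min(2,\frac43(\kappa+1))$, which they conjecture to hold for $a<\min(2,\kappa+\frac32)$.
\end{itemize}
A $3/2$-stable heat mode is known for the harmonic chain \cite{BGJ}, and for anharmonic chains in a nearly harmonic regime \cite{GH}. The index $5/3$ has been derived for a linear chain in a magnetic field \cite{SSS}, where the mechanism is different. For lattice gases, a $5/3$-stable mode driven by a KPZ mode is listed as an open problem in \cite{DS}. For the exponential chain with $\kappa=0$, the resolvent bounds of \cite{BG} prove superdiffusion but do not determine the exponents.

In this paper we derive the $5/3$-stable equation for all $0<\kappa<1/3$. The time scale is $a=\kappa+5/3$, which reaches the diffusive one at $\kappa=1/3$. For $\kappa=0$ we prove that the threshold is exactly $a=5/3$. We also prove the conjecture above, and extend the joint limit theorem from $a\le\kappa+1$ to $a<\min(2,\kappa+3/2)$. We do not identify the limit of the heat mode at $(\kappa,a)=(0,5/3)$ or $(1/3,2)$, nor that of the sound mode at $a=\kappa+3/2$.

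The heat mode of wavelength $n$ is damped by sound waves of wavelength $n^{2/3}$. For $\kappa<1/3$ these are far beyond the reach of perturbation theory. We build a corrector for them out of the Airy line ensemble, and estimate its error by a static multiscale argument. Several ingredients come from elsewhere.
\begin{itemize}
\item The trial function is a softened form of the formulas for the KPZ fixed point \cite{MQR}, and it is a multiplicative functional as in \cite{BCR,BoGo}. Lemma~\ref{lem:lax} is a Lax identity of KP type, compare \cite{QR}.
\item The expansion at the lattice scale is that of the microscopic Cole--Hopf transform \cite{BeGi}.
\item The wedge of angle $2\pi/3$ attached to two replicas appears in \cite{DGK}.
\item Comparison with a solvable dynamics through the Dirichlet form is used in \cite{QS}, and the doubling of boxes follows \cite{GJ}.
\end{itemize}

\subsection*{Outline of the paper}
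Sections~\ref{sec:model} and \ref{sec:spde} define the model and the limiting equation, and Section~\ref{sec:res} contains the results. In Section~\ref{sec:proof} they are deduced from the existence of two correctors. These are constructed in Section~\ref{sec:corr} from a trial function, whose properties are proved in Sections~\ref{sec:airy} and \ref{sec:multi}.

\subsection*{Notations}
Let $\TT=\RR/\ZZ$, $\TT_n=\ZZ/n\ZZ$ and $\Lambda=\lceil(\log n)^2\rceil$. We write $X\lesssim X'$, or $X=O(X')$, if $|X|\le\Lambda^CX'$ for a constant $C$ and all large $n$. \emph{These symbols therefore hide powers of $\log n$.} A random variable is \emph{negligible} if each of its $L^p$ norms, $p<\infty$, decays faster than every power of $n$. An event is \emph{overwhelming} if the indicator of its complement is negligible. Bounds on random variables are understood up to negligible terms. The norm and scalar product of the equilibrium $L^2$ space are $\|\cdot\|$ and $\langle f,g\rangle=\EE[\bar fg]$.

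\section{The model}\label{sec:model}

Fix $b,\gamma,\alpha>0$ and $\kappa\ge0$; the case $\alpha<0$ follows by reflection. Put $\alpha_n=\alpha n^{-\kappa}$ and $V_b(u)=e^{-bu}-1+bu$. The process $\eta(t)\in\RR^{\TT_n}$ has generator
\[
\mc Lf=\alpha_n\sum_{x}\big(V_b'(\eta_{x+1})-V_b'(\eta_{x-1})\big)\partial_{\eta_x}f+\gamma\sum_x\nabla_xf,
\qquad \nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta),
\]
where $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. Let $\xi_x=e^{-b\eta_x}$. Both $\sum\eta_x$ and $\sum\xi_x$ are conserved. We start from an invariant measure under which the $\xi_x$ are independent with a fixed gamma law. As in \cite{ABGS},
\[
\rho=\EE\xi_0,\quad\tau^2=\operatorname{Var}\xi_0,\quad v=\EE\eta_0,\quad\sigma^2=\operatorname{Var}\eta_0,\quad\delta=\operatorname{Cov}(\eta_0,\xi_0).
\]
We also set $\varrho=\rho/\tau$ and $\sigma_H^2=\sigma^2-\delta^2/\tau^2>0$.

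\section{The fractional Ornstein--Uhlenbeck equation}\label{sec:spde}

Let $\mf L$ multiply the test function $\ms e_k(u)=e^{2\pi iku}$ by
\[
\lambda_k=|2\pi k|^{5/3}e^{-i\pi\operatorname{sgn}(k)/6}.
\]

\begin{definition}\label{def:ou}
The \emph{stationary $5/3$-stable Ornstein--Uhlenbeck process} with coefficient $\mf a>0$ is the real, $\mc D'(\TT)$-valued process $\mc H$ such that $\mc H_0$ is a white noise of variance $\sigma_H^2$ and
\[
d\mc H_t(\ms e_k)=-\mf a\lambda_k\mc H_t(\ms e_k)\,dt+\sigma_H\sqrt{2\mf a\operatorname{Re}\lambda_k}\;d\mc B^k_t,\qquad k\ge0 .
\]
The $\mc B^k$ are independent complex Brownian motions, independent of $\mc H_0$, with $\EE|\mc B^k_t|^2=t$.
\end{definition}

Let $\mc P_1>\mc P_2>\cdots$ be the parabolic Airy line ensemble, and let $\mc W$ be an independent two-sided standard Brownian motion. Put
\[
\mf m=\EE\Big[\big(\operatorname{argmax}_x\{\mc P_1(x)+\sqrt2\,\mc W(x)\}\big)^2\Big],\qquad
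\mf a_0=\frac{8\,\Gamma(4/3)\,\mf m}{3\,(2\varrho)^{1/3}\varrho^2b^2\sigma_H^2}.
\]
The number $\mf m\approx0.51$ is the second moment of the stationary KPZ scaling function \cite{PS2,Pi}.

\section{Statement of results}\label{sec:res}

Let $a>0$, $c_n=2b^2\rho\alpha n^{a-\kappa-1}$ and $T^\pm_cf=f(\cdot\pm c)$. The fields of \cite{ABGS} are
\[
\mc Y^n_t(f)=\frac1{\sqrt n}\sum_x(T^+_{c_nt}f)(\tfrac xn)\big(\xi_x(tn^a)-\rho\big),\qquad
\mc V^n_t(f)=\frac1{\sqrt n}\sum_xf(\tfrac xn)\big(\eta_x(tn^a)-v\big).
\]
The first is the sound mode. The heat mode $\mc H^n$ is defined by
\begin{equation}\label{eq:VH}
\mc V^n_t(f)=\mc H^n_t(f)+\frac{\delta}{\tau^2}\,\mc Y^n_t(T^-_{c_nt}f).
\end{equation}
Fix a horizon $t_*>0$. Test functions are smooth.

\begin{theorem}\label{th:heat}
\leavevmode
\begin{enumerate}
\item[(i)] If $\kappa\ge0$ and $a<\min(2,\kappa+\frac53)$, then $\sup_{t\le t_*}|\mc H^n_t(f)-\mc H^n_0(f)|\to0$ in probability.
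\item[(ii)] If $0<\kappa<\frac13$ and $a=\kappa+\frac53$, then $\mc H^n$ converges in law in $\mathbb D([0,t_*],\mc D'(\TT))$ to the process of Definition~\ref{def:ou} with $\mf a=\alpha b^2\tau\,\mf a_0$.
\item[(iii)] If $0\le\kappa<\frac13$, $a>\kappa+\frac53$ and $\int f=0$, then $\int_0^{t_*}\mc H^n_t(f)\,dt\to0$ in $L^2$.
\end{enumerate}
\end{theorem}

The coefficient $\mf a$ does not depend on the noise intensity $\gamma$. The next theorem contains the conjecture stated after Theorem~2 of \cite{ABGS}.

\begin{theorem}\label{th:joint}
If $\kappa\ge0$ and $a<\min(2,\kappa+\frac32)$, then, uniformly in $t\le t_*$ and in probability,
\[
\mc Y^n_t(f)-\mc Y^n_0(f)\to0,\qquad
\mc V^n_t(f)-\mc V^n_0(f)-\frac\delta{\tau^2}\,\mc Y^n_0(T^-_{c_nt}f-f)\to0 .
\]
\end{theorem}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Normalization}
Let $\zeta_x=\xi_x/\tau$ and $u_x=\zeta_x-\varrho$. Then $\zeta_x$ is gamma distributed with shape $\varrho^2$ and rate $\varrho$, so $\EE u=0$, $\EE u^2=1$ and $\EE u^3=2/\varrho$. We measure time in units of $1/\gamma$. The generator becomes
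\[
\ms L=\eps_0A+S,\qquad\eps_0=\frac{\alpha_nb^2\tau}{\gamma},\qquad
A=\sum_x\zeta_x(\zeta_{x+1}-\zeta_{x-1})\partial_{\zeta_x},\qquad S=\sum_x\nabla_x .
\]
The operator $A$ is skew-adjoint, and $S$ is bounded and symmetric. Put
\[
w_x=u_xu_{x+1},\qquad j_x=w_x+\varrho(u_x+u_{x+1}),\qquad\mf e_x=\log\zeta_x-\EE\log\zeta_x-u_x/\varrho .
\]
Locally we use heights, with $h_x-h_{x-1}=u_x$. Then $A=\sum_xj_x\partial_{h_x}$, and the exchange at $x$ changes only $h_x$, by $u_{x+1}-u_x$.

For $q=2\pi k/n$ and a local function $f$, let $[f]=n^{-1/2}\sum_xe^{iqx}f(\zeta_{\cdot+x})$. Write $U=[u_0]$, $H=[\mf e_0]$ and $W=[w_0]$, with an index $k$ when needed. Then $\mc H^n(\ms e_k)=-H_k/b$, $\|H\|^2=b^2\sigma_H^2$, and
\begin{equation}\label{eq:modes}
AU=(1-e^{iq})W-2i\varrho\sin q\;U,\qquad AH=\frac{e^{iq}-1}{\varrho}W,\qquad A[\log\zeta_0]=-2i\sin q\;U .
\end{equation}

The correctors are built for an auxiliary generator
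\[
L=\eps A+S,\qquad\eps=\text{const}\cdot n^{-\kappa'},\qquad 0<\kappa'<\tfrac12 .
\]
We put $c=2\eps\varrho$, $\omega=cq$ and $\iota=\eps_0/\eps$, so that $\ms L=\iota L+(1-\iota)S$.

Let $\Dir(f)=\frac12\sum_x\|\nabla_xf\|^2$, let $\|g\|_{-1}=\sup_f|\langle g,f\rangle|/\Dir(f)^{1/2}$, and let
\[
\|g\|_T^2=\inf\{\|g_1\|_{-1}^2+T\|g_2\|^2:\ g=g_1+g_2\}.
\]
A function has \emph{range} $\ell$ if it depends only on an interval of $\ell$ sites. Its norm $\|\cdot\|_{-1}$ is then computed with the bonds of that interval only. For such $f$ and $k\ne0$, independence and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:ext}
\|[f]\|^2\le C\ell\|f\|^2,\qquad\|[f]\|_{-1}^2\le C\ell\|f\|_{-1}^2,\qquad\Dir([f])^{1/2}\le\sum_x\|\nabla_xf\| .
\end{equation}
We use two standard facts. The exchange dynamics on $\ell$ sites has spectral gap of order $\ell^{-2}$ \cite{CLR}. Also, the forward--backward martingale decomposition \cite[Section~2.5]{KLO} gives, for every real $\omega'$,
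\begin{equation}\label{eq:KV}
\EE\sup_{t\le T}\Big|\int_0^te^{i\omega's}g(\zeta(s))\,ds\Big|^2\le CT\|g\|_T^2 .
\end{equation}

\begin{lemma}\label{lem:sup}
(a) If $|f|\le K$ on an overwhelming event and $\|Af\|\le n^C$, then $\sup_{t\le n^2}|f(\zeta(t))|\le K+1/n$ with probability at least $1-n^{-2}$.

(b) $\EE\sup_{t\le n^2}|f(\zeta(t))|^2\le Cn^2(\|f\|^2+\|\ms Lf\|^2)$.
\end{lemma}

\begin{proof}
(a) The configuration has the equilibrium law at the times of $n^{-C'}\ZZ$ and just after each exchange. A union bound handles these times. In between, $f$ moves by at most $\eps_0n^{-C'/2}(\int_0^{n^2}|Af|^2dt)^{1/2}$, and we take $C'$ large. For (b), apply Dynkin's formula and Doob's inequality on each unit time interval.
\end{proof}

\subsection{The two correctors}
The following statements hold uniformly in $1\le|k|,|k'|\le\Lambda$.

\begin{proposition}\label{prop:heat}
Let $\kappa'<\frac13$, $T=n^{5/3}/\eps$ and $\nu>0$. There are $\nu'>0$ and functions $\Theta_k=\Theta'_k+\Theta''_k$, both terms being of the form $[\,\cdot\,]$, such that:
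\begin{enumerate}
\item[(a)] $L(H_k+\Theta_k)=-T^{-1}\mf a_0\lambda_kH_k+\ms R_k$, with $T\|\ms R_k\|_T^2\le n^{-\nu'}$;
\item[(b)] $T\Dir(H_k+\Theta_k'')\le n^{-\nu'}$, $T\Dir(\Theta_k')\le n^\nu$, and $\operatorname{Var}\big(T\sum_x\nabla_x\Theta'_k\,\overline{\nabla_x\Theta'_{k'}}\big)\le n^{-\nu'}$;
\item[(c)] $|\Theta'_k|\le n^{-\nu'}$, $\|\Theta_k\|\le n^{-\nu'}$, and $\sup_{t\le n^2}|\Theta_k(\zeta(t))|\le n^{-\nu'}$ with probability at least $1-n^{-\nu'}$.
\end{enumerate}
Moreover $\Theta'_{-k}=\overline{\Theta'_k}$.
\end{proposition}

\begin{proposition}\label{prop:sound}
Let $R=n^{1-\nu}$ with $0<\nu<1-2\kappa'$, and let $T=R^{3/2}/\eps$. There is $\Xi_k$ with $|\Xi_k|\lesssim(R/n)^{1/2}$, $\|A\Xi_k\|\le n^C$ and
\[
T\|(L+i\omega)(U_k+\Xi_k)\|_T^2+T\Dir(U_k+\Xi_k)\lesssim(R/n)^2 .
\]
\end{proposition}

\subsection{The Fourier modes of the heat field}
Dynkin's formula gives
\begin{multline}\label{eq:dynkin}
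(H_k+\Theta_k)(t)-(H_k+\Theta_k)(0)=-\frac{\iota\mf a_0\lambda_k}T\int_0^tH_k\,ds+M_k(t)\\
+\int_0^t\big\{\iota\ms R_k+(1-\iota)S(H_k+\Theta_k)\big\}ds,
\end{multline}
where $M_k$ is a martingale with $\EE|M_k(t)|^2=2t\Dir(H_k+\Theta_k)$. Note that $\|Sf\|_{-1}^2=\Dir(f)$. Choose $\eps=\eps_0$ if $0<\kappa<\frac13$, $\eps=n^{-\nu}$ if $\kappa=0$, and $\eps=n^{-1/3+\nu}$ if $\kappa\ge\frac13$. In all cases $\iota\le Cn^\nu$.

In case (i), the times involved are at most $n^{-5\nu}T$ when $\nu$ is small. By \eqref{eq:KV} and Doob's inequality, the right side of \eqref{eq:dynkin} is bounded in $L^2$, uniformly in time, by a negative power of $n$.

In case (iii) we have $\iota\ge1$, and $t=\gamma t_*n^a\ge n^{3\nu}T$ when $\nu$ is small. Divide \eqref{eq:dynkin} by $\iota t/T$ and use $\|\ms R_k\|_t^2\le(t/T)\|\ms R_k\|_T^2$. This gives $\|t^{-1}\int_0^tH_k\,ds\|\to0$ for each $k\ne0$. Since $\|H_k\|$ is constant, (iii) follows.

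In case (ii), $\iota=1$. Equation \eqref{eq:dynkin} at $t=T$ gives $T\Dir(H_k+\Theta_k)\le Ck^4$. Pass to a subsequence along which these numbers converge. By (b), $M_k(\cdot\,T)$ is asymptotic to the martingale of $\Theta'_k$. The brackets of the latter martingales concentrate by (b), and their means vanish for $k\ne k'$ by translation invariance. The first bound in (c) gives the Lindeberg condition. By the martingale central limit theorem \cite[Chapter~VIII]{JS}, the $M_k(\cdot\,T)$, $k\ge1$, converge to independent complex Brownian motions, independent of the initial field. The initial field converges to a white noise.

Hence the modes $H_k(\cdot\,T)$ converge jointly to Ornstein--Uhlenbeck processes with drifts $-\mf a_0\lambda_k$. These are stationary, which determines the variances of the Brownian motions. So the limit does not depend on the subsequence. Finally $\gamma n^a/T=\alpha b^2\tau$, which gives the value of $\mf a$.

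\subsection{Tightness}
By Lemma~\ref{lem:sup}(a), with probability tending to one we have $|H_k(t)|+|U_k(t)|\le\Lambda$ for all $k$ and all $t\le n^2$. So the modes $|k|>\Lambda$ do not contribute to a smooth test function, and (i) follows. In case (ii), \eqref{eq:dynkin} shows that, off an event of vanishing probability, $\sup_{t\le CT}|H_k(t)|$ has mean at most $C'k^2$ for all $1\le|k|\le\Lambda$. So the Fourier series of $\mc H^n_t(f)$ can be truncated, uniformly in $t\le t_*$ and in large $n$. Mitoma's criterion completes the proof of Theorem~\ref{th:heat}. \qed

\subsection{Proof of Theorem~\ref{th:joint}}
Take $R=n^{1-2\nu}$. Let $\eps=\eps_0$ if $0<\kappa<\frac12$, $\eps=n^{-\nu}$ if $\kappa=0$, and $\eps=n^{-1/2+2\nu}$ if $\kappa\ge\frac12$. For small $\nu$ we have $\gamma t_*n^a\le T/(1+\iota)$, where $T=R^{3/2}/\eps$. In microscopic time, $\mc Y^n(\ms e_k)$ equals $\tau e^{i\iota\omega t}U_k(t)$. Apply Dynkin's formula to $e^{i\iota\omega t}(U_k+\Xi_k)$. By Proposition~\ref{prop:sound}, \eqref{eq:KV} and Lemma~\ref{lem:sup}, the increments of $\mc Y^n(\ms e_k)$ are $O((1+\iota)R/n+(R/n)^{1/2})=O(n^{-\nu})$ in probability, uniformly in time. Summing over the modes as above proves the first claim, uniformly over the translates of $f$. The second follows from \eqref{eq:VH} and Theorem~\ref{th:heat}(i). \qed

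\section{Construction of the correctors}\label{sec:corr}

\subsection{The trial function}
For $s>0$ and $y_0\in[0,1]$ put
\[
R=2(\eps s)^{2/3},\qquad B^i(y)=\sqrt{R/2}\;\mc P_i\big((y-y_0)/R\big).
\]
These curves look locally like standard Brownian motions. They are independent of the chain, and $\EE_B$ denotes the average over them. We assume $\Lambda^{2C_0}\eps^{-2}\le R\le n$, with $C_0$ a large constant. Let $Y$ be the power of two in $[\Lambda R,2\Lambda R)$.

Let $\ms k_0$ be a smooth even probability density on $[-1,1]$, and let $\ms k=\mathbf 1_{[-1/2,1/2]}*\eps\ms k_0(\eps\,\cdot)$. Then $\sum_{x\in\ZZ}\ms k(y-x)=1$. Define
\[
Z=\sum_{i\ge1}e^{\eps B^i},\qquad Q(y)=\sum_{|x|\le Y}e^{\eps h_x}\ms k(y-x),\qquad\ms Z=\int QZ\,dy,\qquad F=\eps^{-1}\EE_B\log\ms Z .
\]
The function $f=F-h_0$ depends only on the increments, and has range $2Y$. Put $G_x=h_x+B^1(x)$. Maxima of $G$ are taken over the integers $|x|\le Y$.

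\begin{proposition}\label{prop:F}
(a) The sites $|x|\ge\Lambda R/2$ contribute negligibly to $F$. Moreover $|f|\lesssim R^{1/2}$, $|F-\EE_B\max G|\lesssim\eps^{-1}$, $\sum_x|\partial_{h_x}F|=1$, and
\[
\max_x|\nabla_xF|\lesssim\eps^2,\qquad\sum_x|\nabla_xF|\lesssim1,\qquad\Dir(F)\lesssim\eps R^{-1/2}.
\]

(b) If $\phi\in C_c^\infty(1,2)$ and $|\omega|s_1$ is at least a positive power of $n$, then $s_1^{-1}\int e^{-i\omega s}\phi(s/s_1)f\,ds$ is negligible.

(c) There are functions $\chi,g,\tilde g,X$ of range $4Y$ such that, with $Y$ held fixed in $\partial_s$,
\begin{equation}\label{eq:main}
(L-\partial_s-c\,\partial_{y_0})F=L\chi+g+\tilde g+X,
\end{equation}
\begin{equation}\label{eq:adm}
\begin{gathered}
|\chi|+\sum_x|\nabla_x\chi|\lesssim\eps^2,\qquad\Dir(\chi)\lesssim\eps R^{-1/2},\\
\|g\|_{-1}^2\lesssim\eps^2R^{-1/2},\qquad\|\tilde g\|\lesssim\eps^{1/2}R^{-3/2},
\end{gathered}
\end{equation}
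and $\|X\|\lesssim R^{-3/2}$, $\sum_x|\partial_{h_x}X|\le4\eps|X|$.
\end{proposition}

The proof occupies Sections~\ref{sec:airy} and \ref{sec:multi}. The functions $f,\chi,X$ and their first derivatives have moments bounded by powers of $n$.

Let $\mathbf f_s=[\int_0^1e^{iqy_0}f\,dy_0]$, and define $\mathbf E_s$ in the same way from the right side of \eqref{eq:main}. Up to a negligible term, $f$ at $y_0=1$ is $u_1$ plus the translate of $f$ at $y_0=0$. Also $Lh_0=\eps j_0+u_1-u_0$. An integration by parts in $y_0$ therefore gives
\begin{equation}\label{eq:fourier}
L\mathbf f_s=(\partial_s-i\omega)\mathbf f_s-\eps\mu_qW+O(|q|)\,U+\mathbf E_s,\qquad\mu_q=\int_0^1e^{iqy}dy,
\end{equation}
up to negligible terms. The jumps of $\mathbf f_s$ caused by changes of $Y$ are negligible too.

\begin{proof}[Proof of Proposition~\ref{prop:sound}]
Let $\Xi$ be $(1-e^{iq})/\mu_q$ times the average over $s\in[T,2T]$ of $[\int_0^1e^{iqy_0}(f-\chi)dy_0]$. Then $|\Xi|\lesssim|q|\sqrt{nR}$, and $\Dir(U+\Xi)\lesssim q^2\eps R^{1/2}$ by \eqref{eq:ext}. By \eqref{eq:modes} and \eqref{eq:fourier}, the terms in $W$ cancel in $(L+i\omega)(U+\Xi)$. The term coming from $g$ has squared $H_{-1}$ norm $O(q^2\eps^2R^{1/2})$. The remaining terms have $L^2$ norm
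\[
O\big(q^2+|q|(R/T+R^{-1}+|\omega|\eps^2R^{1/2})\big)=O(|q|R/T),
\]
where we used $\eps^2R\ge1$.
\end{proof}

\subsection{A Boltzmann--Gibbs principle}
Let $\varphi=\sum_j\varphi_j$ be the Hoeffding decomposition of a local function. Thus $\varphi_j$ is an orthogonal sum of terms which depend on $j$ sites and are centered in each of them. Let $\varphi_{uu}$ be the projection of $\varphi$ on the span of the $u_xu_{x'}$, $x\ne x'$.

\begin{lemma}\label{lem:BG}
Let $\varphi$ have range $\ell\le\sqrt T\le n/10$.
\begin{enumerate}
\item[(a)] $\|[\varphi_{\ge3}]\|_T^2\lesssim\ell^3\|\varphi\|^2$ and $\|[\varphi_{\ge2}]\|_T^2\lesssim\ell^2\sqrt T\,\|\varphi\|^2$.
\item[(b)] $\|[\varphi_{uu}]-\theta W\|_{-1}^2\lesssim\ell^3\|\varphi\|^2$ for a number $\theta$ with $|\theta|\le\ell\|\varphi\|$.
\item[(c)] If $\Sigma=\sum_x|\partial_{h_x}\varphi|$ has moments bounded by powers of $n$, then $\|\varphi_2-\varphi_{uu}\|\lesssim\|\Sigma\|$.
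\item[(d)] If $\psi=\psi(\zeta_0)$ is orthogonal to $1,\zeta_0,\log\zeta_0$, there is a local function $\varphi'$ such that
\begin{gather*}
\|[\varphi']\|+\|A[\varphi']\|+\|S[\varphi']\|\le C\|\psi\|/\eps,\\
\|[\psi]-L[\varphi']\|_T^2\lesssim(\eps^{-2}+\sqrt T)\|\psi\|^2 .
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Pi_m$ average over the permutations of nested intervals of lengths $m=\ell,2\ell,\dots$, up to $m\approx\sqrt T$. Counting subsets gives $\|\Pi_m\varphi_j\|^2\le(\ell/m)^j\|\varphi_j\|^2$. By \eqref{eq:ext} and the spectral gap, $[(\Pi_m-\Pi_{2m})\varphi_{\ge j}]$ has squared $H_{-1}$ norm at most $Cm^3(\ell/m)^j\|\varphi\|^2$. The same bound holds for $(1-\Pi_\ell)\varphi_{\ge j}$, and for $T$ times the squared $L^2$ norm of the last term.

(b) We have $\Pi_\ell\varphi_{uu}=\theta\,\Pi_\ell w_0$, where $\theta$ is the sum of the coefficients. Apply the estimates in (a) to $\varphi_{uu}$, and to $w_0$ up to $m=\ell$.

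(c) Write $\varphi_{xx'}$ for the component on $\{x,x'\}$. The Poincar\'e inequality for the gamma law is $\operatorname{Var}\phi\le\varrho^{-1}\EE[\zeta|\phi'|^2]$. Hence the part of $\varphi_{xx'}$ orthogonal to the functions linear in $u_x$ has squared norm at most $C\EE[\zeta_x|(\partial_{u_x}\varphi)_{xx'}|^2]$. The factor $\zeta_x$ may be replaced by $\Lambda$.

Now $\partial_{u_x}\varphi=\sum_{z\ge x}\partial_{h_z}\varphi$ is a sum of terms $\partial_J\varphi=\sum_{z\in J}\partial_{h_z}\varphi$, with at most one dyadic interval $J$ of each length. For a fixed length, Bessel's inequality bounds the sum over $x,x'$ by $2\sum_J\|\partial_J\varphi\|^2\le2\|\Sigma\|^2$.

(d) Solve $\zeta\phi'-\varrho u\phi=\psi$. Expanding a primitive of $\phi$ in Laguerre polynomials gives $\|\psi\|^2=\|\zeta\phi'\|^2+\varrho\EE[\zeta|\phi|^2]$. Hence $\|\zeta\phi'\|+\|(1+\zeta)\phi\|\le C\|\psi\|$. Integration by parts gives $\EE\phi=-\EE[\psi\log\zeta]=0$ and $\EE[\zeta\phi]=-\EE[\psi\zeta]=0$. Put
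\[
\varphi'=\big(\phi(\zeta_0)u_1-\phi(\zeta_1)u_0\big)/(2\eps).
\]
A direct computation shows that $\eps A\varphi'$ equals $\frac12(\psi(\zeta_0)+\psi(\zeta_1))$ plus terms of degree at least two, of range four and of norm at most $C\|\psi\|$. We conclude with (a) and $\|S[\varphi']\|^2_{-1}=\Dir([\varphi'])$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:heat}}
Put $\ms D=\eps n^{1/3}$. This is a positive power of $n$, and $n^{-2}T=1/\ms D$. Let $M$ be a very small power of $n$, chosen at the end. In this proof $\lesssim$ and $O$ also hide fixed powers of $M$.

\emph{Step 1: the main corrector.} Let $s_0$ be given by $R=\Lambda^{2C_0}\eps^{-2}$, and let $s_1=Mn/\eps$. Let $\vartheta$ be smooth, equal to $1$ near $[0,1]$ and to $0$ near $[2,\infty)$. Put
\[
m(s)=i\omega e^{-i\omega s}\vartheta(s/s_1),\qquad\theta'=\int_{s_0}^\infty\!\!\int_0^1m(s)e^{iqy_0}(f-\chi)\,dy_0\,ds .
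\]
All the functions involved have range $\ell\lesssim n^{2/3}$. Multiply \eqref{eq:fourier} by $m$ and integrate by parts. The term containing $\vartheta'$ is negligible by Proposition~\ref{prop:F}(b). We obtain
\[
L[\theta']=-\eps m_0W+[g_*+\tilde g_*+X_*]+O(1/n)\,U,\qquad m_0=1+O(\ms D^{-3}).
\]
Here $g_*,\tilde g_*,X_*$ are the integrals of $g,\tilde g,X$, and $X_*$ also contains the boundary term at $s_0$. Since $\int|m|R^{-3/2}ds\lesssim1/n$,
\[
\|g_*\|_{-1}^2\lesssim\eps^2n^{-1/3},\quad\|\tilde g_*\|\lesssim\frac{\eps^{1/2}}n,\quad\|X_*\|\lesssim\frac1n,\quad\Big\|\sum_x|\partial_{h_x}X_*|\Big\|\lesssim\frac\eps n .
\]

\emph{Step 2: the remainders.} By \eqref{eq:ext} and Lemma~\ref{lem:BG}(a)--(c), the squared norm $\|\cdot\|_T^2$ is
\begin{itemize}
\item $O(\eps\ms D)$ for $[g_*]$;
\item $O(\ms D^{1/2})$ for $[(\tilde g_*)_{\ge2}]$ and $[(X_*)_2-(X_*)_{uu}]$;
\item $O(1)$ for $[(X_*)_{\ge3}]$ and $[(X_*)_{uu}]-\theta W$, where $\theta=O(\eps/\ms D)$.
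\end{itemize}
The terms of degree one add up to $[\psi]$, with $\psi=\psi(\zeta_0)$ and $\|\psi\|\lesssim n^{-2/3}$. We keep the component of $\psi$ along $\mf e_0$. The component along $u_0$ is removed by the last identity in \eqref{eq:modes}, and the rest by Lemma~\ref{lem:BG}(d). These two steps add a corrector $[\theta'']$ with $\Dir([\theta''])\lesssim1$, and errors with $\|\cdot\|_T^2\lesssim1$. Thus
\[
L[\theta'+\theta'']=-\eps m_1W+m_2H+\ms R',\qquad m_1=1+O(\ms D^{-1}),\quad\|\ms R'\|_T^2\lesssim\eps\ms D+\ms D^{1/2},
\]
for some number $m_2$. Let $\Theta'$ and $\Theta''$ be $[\theta']$ and $[\theta'']$ multiplied by $(e^{iq}-1)/(\varrho m_1)$. By \eqref{eq:modes},
\begin{equation}\label{eq:lambda}
L(H+\Theta)=-\lambda'H+\ms R,\qquad T\|\ms R\|_T^2\lesssim\eps+\ms D^{-1/2},
\end{equation}
for some number $\lambda'$.

\emph{Step 3: assertions (b) and (c).} We have $T\Dir(H+\Theta'')\lesssim1/\ms D$, and $T\Dir(\Theta')\lesssim1$ by \eqref{eq:ext}. Next, $|\Theta'|\lesssim n^{-1/6}$, and the multiple of $[\log\zeta_0]$ in $\Theta''$ is $O(n^{-2/3}/\eps)$. Lemma~\ref{lem:sup}(a) applies to both. For the rest of $\Theta''$, Lemma~\ref{lem:sup}(b) gives the bound $O(n^{-4/3}\eps^{-2})$. This proves (c).

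Write $\nabla_x\Theta'_k=n^{-1/2}e^{iqx}d_{k,x}$. The sequence $d_{k,x}$ is stationary, of range $C\ell$, and $\EE|d_{k,x}|^2\lesssim1/T$. The pointwise bounds of Proposition~\ref{prop:F} give $|d_{k,x}|\lesssim\eps^2\ell/n$. They also show that the average of $|d_{k,x}|$ over $\ell$ consecutive sites is $O(1/n)$. Splitting $\TT_n$ into blocks of length $\ell$, we get
\[
\operatorname{Var}\Big(\frac Tn\sum_xd_{k,x}\overline{d_{k',x}}\Big)\lesssim T^2\cdot\frac\ell n\cdot\frac{\eps^2\ell}{n^2}\cdot\frac1T\lesssim\eps .
\]

\emph{Step 4: the coefficient.} Take the scalar product of \eqref{eq:lambda} with $H$. Using \eqref{eq:modes} and $T\Dir(H)\lesssim1/\ms D$, we find that $T\lambda'$ equals
\[
\frac{T|e^{iq}-1|^2}{\varrho^2\|H\|^2m_1}\,K,\qquad K=\eps\langle W,[\theta']\rangle,
\]
up to a negative power of $n$. The part $\chi$ of $\theta'$ contributes $O(\eps^2\ms D)$ to $K$. To compute the rest, put
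\[
P(s)=\int_0^1\sum_x\frac{1-e^{iq(y_0-x)}}{iq}\,\EE[u_xf]\,dy_0 .
\]
Take the scalar product of \eqref{eq:fourier} with $U$, subtract the same identity at $q=0$, and divide by $iq$. This gives
\[
\eps(1+O(|q|))\langle W,\mathbf f_s\rangle=P'(s)+O\big(1+\eps R^{1/4}+\eps^3R^{1/2}\big).
\]
Indeed, $\tilde g+X$ contributes $O(Y^{3/2}\|\tilde g+X\|)$ and $g$ contributes $O(Y^{1/2}\|g\|_{-1})$. By \eqref{eq:modes}, $L\chi$ contributes $O(\eps Y^{1/2}\|\chi\|)$.

Couple $h$ with a Brownian motion within distance $\Lambda$ \cite{KMT}, and use Proposition~\ref{prop:F}(a). For a Brownian $h$, Gaussian integration by parts gives
\[
\EE\Big[\max(h+B^1)\int y\,dh(y)\Big]=\tfrac12\EE\big[(\operatorname{argmax}(h+B^1))^2\big].
\]
By scaling, $P(s)=2\mf m(\eps s)^{4/3}+O(R^{3/2}/\eps+|q|R^3)$. After an integration by parts in $s$, this error contributes $O(1)$ to $\int mP'$. Therefore
\[
K=\tfrac83\Gamma(\tfrac43)\,\mf m\,\eps^{4/3}(i\omega)^{-1/3}+O(\ms D^{1/2}+\eps^2\ms D).
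\]
Since $\omega=2\eps\varrho q$, the difference $T\lambda'-\mf a_0\lambda_k$ is bounded by a negative power of $n$, provided $M$ is a small enough power. We absorb it into $\ms R$. \qed

\section{Estimates on the trial function}\label{sec:airy}

We use the following facts about $\mc A_i(x)=\mc P_i(x)+x^2$.
\begin{enumerate}
\item[(A1)] The ensemble $\mc A$ is stationary and determinantal, with the extended Airy kernel \cite{PS1}. In particular $\mc A_1(0)$ has exponentially bounded tails, and $\PP(\mc A_i(0)>-i^{2/3}/C)\le Ce^{-i/C}$.
\item[(A2)] Given everything else, $\mc P_1$ on an interval is a Brownian bridge of variance $2$ conditioned to stay above $\mc P_2$ \cite{CH}.
\item[(A3)] On $[-1,1]$, the increments of $(\mc P_1,\mc P_2)$ have a bounded density with respect to those of two independent Brownian motions of variance $2$ \cite{Dau}.
\item[(A4)] $\PP(|\mc A_i(x)-\mc A_i(0)|>t\sqrt x)\le e^{Ci-t^2/C}$ for $0<x\le1$ \cite{DV}.
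\end{enumerate}
To \emph{resample} $B^1$ on an interval $I$ is to replace it there by an unconditioned Brownian bridge.

\subsection{Typical configurations}

\begin{lemma}\label{lem:good}
The following hold on $[-2Y,2Y]$ on an overwhelming event.
\begin{enumerate}
\item[(a)] $|h_x-h_{x'}|\le\Lambda|x-x'|^{1/2}$, and $|B^i(y)-B^i(y')|\le\Lambda^2(1+|y-y'|)^{1/2}$ for $i\le\Lambda^2$. The other lines make up a negligible fraction of $Z$.
\item[(b)] $G_x\le\max G-\Lambda\sqrt R$ for $|x|\ge\Lambda R/2$.
\item[(c)] For each integer $t\in[1,n]$, the set $\{x:G_x\ge\max G-t\}$ is covered by $\Lambda^9$ intervals of length $t^2$.
\item[(d)] A fixed centered local polynomial in the increments of $h$ has a sum $O(\sqrt m)$ over any $m$ consecutive sites.
\end{enumerate}
The statements about $h$ and $B^1$ remain true after resampling on a given interval.
\end{lemma}

\begin{proof}
Items (a) and (d) follow from (A1), (A4), concentration for independent variables and chaining. Item (b) follows since $|B^1(y)+(y-y_0)^2/(4\eps s)|\le\Lambda\sqrt R$.

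On an interval of length $CR/\Lambda^6$, the Cameron--Martin factor due to the parabola is bounded on the event (a). So by (A3), on that event, the law of the increments of $(B^1,B^2)$ there is at most a constant times Wiener measure. The same holds for a resampled bridge on subintervals of length $|I|/\Lambda^6$.

On each such piece we may therefore treat $G$ as a centered random walk. Fix the first point $x_0$ of the set in (c), at the cost of a union bound. After each visit to $[G_{x_0}-t,\infty)$, the walk exceeds $G_{x_0}+t\ge\max G$ within $t^2$ steps with probability bounded below. So $\Lambda$ visits at mutual distances at least $t^2$ have probability at most $Ce^{-\Lambda/C}$.
\end{proof}

Let $N_x^r$ and $C_x^r$ denote events of the form
\[
N_x^r=\{\max G-G_x\lesssim\sqrt r\},\qquad C_x^r=\{B^1(x)-B^2(x)\lesssim\sqrt r\}.
\]
The hidden power of $\Lambda$ will be increased finitely many times, independently of $C_0$.

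\begin{lemma}\label{lem:cone}
For $|x|\le Y$ and $r\ge1$,
\[
\EE\big[\PP(N^r_x\mid h)^2\big]\lesssim(r/R)^{3/2},\qquad
\Big\|\sum_{x\in r\ZZ,\,|x|\le Y}\PP(N^r_x\cap C^r_x\mid h)\Big\|\lesssim(r/R)^{3/2}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:good}(b) we may assume $|x|\le Y/2$. We keep only the constraints on the increments within distance $R'=R/\Lambda^6$ of $x$. By the domination just used and \cite{KMT}, we may treat $h,B^1,B^2$ there as independent Brownian motions. A planar Brownian motion started within $O(\sqrt r)$ of the tip of a wedge of angle $\theta$ survives for time $R'$ with probability $O((r/R)^{\pi/2\theta})$ \cite{Spi}. The two sides of $x$ together give $(r/R)^{\pi/\theta}$.

The first expectation involves $h+B^1$ and $h+\tilde B^1$, with $\tilde B^1$ an independent copy. Their correlation is $1/2$, so $\theta=2\pi/3$.

Since $B^2<B^1$, the event $C_x^r$ bounds the increments of $B^2-B^1$ from above, so $\theta=\pi$. The event $N_x^r\cap C_x^r$ also bounds those of $h+B^1$. The correlation is now $-1/2$, so $\theta=\pi/3$.

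Both probabilities carry a further factor $O((r/R)^{1/2})$. To see this, add to $B^1$ a trapezoidal bump of height $t\le\sqrt{R'}/\Lambda^3$, constant within $R'$ of $x$ and zero beyond $2R'$. This preserves the order of the lines and the constraints on the increments. By (A2) and Lemma~\ref{lem:good}(a), it reduces probabilities by at most a constant factor. For heights spaced by twice the threshold in $C_x^r$, the images are disjoint.

Thus $\PP(C_x^r)\lesssim(r/R)^{3/2}$ and $\PP(N_x^r\cap C_x^r)\lesssim(r/R)^{7/2}$. The sum in the statement is therefore $O((r/R)^{1/2})$ for every $h$, and has mean $O((r/R)^{5/2})$.
\end{proof}

Put $e_x=e^{\eps h_x}\mathbf 1_{|x|\le Y}$, $\bar Z=\ms k*Z$ and $z_x=e_x\bar Z(x)$, so that $\ms Z=\sum z_x$. Let $r_0=\lceil\eps^{-2}\rceil$. By Lemma~\ref{lem:good}(a),
\begin{equation}\label{eq:z}
z_x\lesssim\eps^2\,\ms Z\,\mathbf 1_{N_x^{r_0}},\qquad z_{x'}=z_x(1+O(\eps^{1/2}))\quad\text{for }|x-x'|\le C/\eps,
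\end{equation}
away from $\pm Y$, where all terms are negligible. Since $|\nabla_x\log\ms Z|\lesssim\eps z_x/\ms Z$, Proposition~\ref{prop:F}(a) follows from \eqref{eq:z} and Lemmas~\ref{lem:good} and \ref{lem:cone}.

\subsection{The time derivative}
Let $Q\ge0$ be any smooth function supported inside $(p,p')$. Put
\[
\ms V(y,\beta)=Q(y)e^{\eps\beta},\qquad\ms O=-\partial_y^2\ms V+\eps^2\ms V^2-\eps^4\ms V/12 .
\]
Let $\ms p(\beta,\beta')$ be the Brownian transition density from $(p,\beta)$ to $(p',\beta')$. Let $\ms T[\Psi]$ be $\ms p$ times the bridge expectation of $\Psi e^{-\int\ms V}$, integrals being taken along the path.

\begin{lemma}\label{lem:lax}
$\ms T[\int\ms O]=\frac\eps3(\partial_\beta^3+\partial_{\beta'}^3)\ms T[1]$ and $\ms T[\int\partial_y\ms V]=\frac12(\partial_\beta^2-\partial_{\beta'}^2)\ms T[1]$.
\end{lemma}

\begin{proof}
Let $\partial$ be the derivative in the height variable, and put
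\[
\ms H=\tfrac12\partial^2-\ms V,\qquad\ms X=\partial^3-3\ms V\partial-\tfrac32\eps\ms V+3\eps^{-1}(\partial_y\ms V).
\]
Since $\partial\ms V=\eps\ms V$, one finds $\ms H\ms X-\ms X\ms H+\partial_y\ms X=-3\ms O/\eps$. Let $\phi$ and $\psi$ be the killed transition densities from the left end and to the right end. Then $\partial_y\phi=\ms H\phi$ and $\partial_y\psi=-\ms H\psi$, and both have Gaussian decay together with their derivatives. Integrate $\partial_y\int\phi\,\ms X\psi$ and $\partial_y\int\phi\,\ms H\psi$ across the support of $Q$.
\end{proof}

Return to our $Q$, and let $D=e^{-\ms Z}$, $-p=p'=2Y$ and $t=\eps s$. Put
\[
\ms a_t(\beta)=\frac1{2\pi i}\int e^{tz^3/3-Yz^2-\beta z}\,dz,
\]
along a contour from $\infty e^{-i\pi/3}$ to $\infty e^{i\pi/3}$. The path integral form \cite{BCR} of (A1) reads $\EE_BD=\det(1-\ms K)_{L^2(\RR_+)}$, where
\begin{equation}\label{eq:fred}
\ms K(\mu,\mu')=\iint\ms a_t(\beta+\mu)\,(\ms p-\ms T[1])(\beta,\beta')\,\ms a_t(\beta'+\mu')\,d\beta\,d\beta' .
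\end{equation}
It is obtained from finitely many times by Riemann sums. To check convergence, note that $\ms a_t$ is $e^{-Y\beta/t}$ times an Airy function, that $Y/t<\eps/4$, and that $\ms p-\ms T[1]$ and its derivatives decay like $e^{\eps\beta}$ as $\beta\approx\beta'\to-\infty$.

Now $\partial_t\ms a_t=-\ms a_t'''/3$. Integrate by parts in \eqref{eq:fred} and apply Lemma~\ref{lem:lax}. We find that $\partial_s\ms K$ is the derivative of $\ms K$ when $\ms V$ varies in the direction $-\ms O$; this derivative is defined by linearity from non-negative directions. Hence
\[
\partial_s\EE_BD=\EE_B\Big[D\sum_i\int\ms O(y,B^i(y))\,dy\Big].
\]
Define
\begin{equation}\label{eq:E}
\mc BD=D\int\Big(-Q''Z-cQ'Z-\frac{\eps^4}{12}QZ+\eps^2Q^2Z^2\Big)dy,\qquad E=LD-\mc BD .
\end{equation}
For a function $\Psi(h,B)$ write $\Psi^\natural=\int_\RR\Psi(h+l,B)\,dl$. Up to a constant,
\begin{equation}\label{eq:level}
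\eps^{-1}\log\ms Z=\int_\RR\big(\mathbf 1_{l<0}-D(h+l)\big)dl .
\end{equation}
It follows that
\begin{equation}\label{eq:EX}
(L-\partial_s-c\,\partial_{y_0})F=-\EE_BE^\natural+X,\qquad X=-\eps\,\EE_B\Big[\ms Z^{-2}\int Q^2\sum_{i\ne j}e^{\eps(B^i+B^j)}\Big].
\end{equation}
Clearly $\sum_x|\partial_{h_x}X|\le4\eps|X|$. By \eqref{eq:z}, the expression in brackets is $O(\eps^2)$, and it is negligible unless some $N_x^{r_0}\cap C_x^{r_0}$ occurs. Lemma~\ref{lem:cone} gives $\|X\|\lesssim R^{-3/2}$.

\subsection{Proof of Proposition~\ref{prop:F}(b)}
Fix a typical $h$ with $h_0=0$, and use a single $Y$ for $s\in[s_1,2s_1]$. Up to negligible errors, we may restrict \eqref{eq:level} to $|l|\le\Lambda^2\sqrt R$, and set $\ms V$ to zero for $\beta<-\Lambda^3\sqrt R$. Rescale so that $t$ is of order one. The truncated determinant $\ms d(t)$ lies in $[0,1]$ for real $t$.

For $t$ in a fixed complex neighbourhood, $\beta$ real and $\mu$ complex, the contour integral gives
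\[
|\ms a_t(\beta+\mu)|\le\exp\{C(\Lambda^3+|\mu|^{3/2}+\beta_-^{3/2})-\beta\}.
\]
After the truncation, $\ms p-\ms T[1]\le\exp\{\Lambda^C-(\beta_-^2+(\beta'_-)^2+(\beta-\beta')^2)/(C\Lambda)\}$. Hence $|\ms K|\le e^{\Lambda^C-\mu-\mu'}$ on $\RR_+^2$. Moreover $\ms K$ is entire in $\mu$, with the bound $e^{\Lambda^C+C|\mu|^{3/2}-\mu'}$.

Restrict to $\mu\le\sqrt j$ and take the Taylor polynomial of degree $j-2$. This shows that the $j$-th singular value of $\ms K$ is at most $e^{\Lambda^C-\sqrt j/C}$. Hence $|\ms d(t)|\le e^{\Lambda^{C'}}$. By the two-constants theorem, $|\ms d|\le e$ within distance $\Lambda^{-C''}$ of the real axis. So each derivative of $\ms d$ is $O(1)$, and repeated integration by parts in $s$ proves the claim. \qed

\section{The multiscale estimate}\label{sec:multi}

Write $\Psi\sim0$ if $\EE_B\Psi^\natural=L\chi+g+\tilde g$ with the bounds \eqref{eq:adm}. By \eqref{eq:EX}, it remains to prove that $E\sim0$.

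All estimates below are made on overwhelming events such as that of Lemma~\ref{lem:good}. This is legitimate because the level integrals that occur have moments bounded by powers of $n$. Indeed, they are controlled by powers of the oscillations of the paths, by exponentials of $C\eps$ times local oscillations, and by $Ze^{-\eps B^1}$.

\subsection{Centered terms}
The scales are $r=2^jr_0$. A \emph{window} of scale $r$ is an integer interval $I\subset[-Y,Y]$ with $r\le|I|\lesssim r$. In a \emph{family} of windows, each site is covered $O(1)$ times.

Let $\Pi^h_I$ average over the permutations of the increments of $h$ in $I$, keeping the heights at its ends and outside fixed. Let $\Pi_I^B$ average over the resampling of $B^1$ on $I$, and put $\Pi_I=\Pi^h_I\Pi^B_I$. We say that $\Psi$ has \emph{size} $\ms w$ in $I$ if
\[
|\Psi|^\natural\lesssim\ms w\,\mathbf 1_{N_x^r},\qquad x\text{ an endpoint of }I.
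\]
For functions of $(h,B^1)$ we require this also after resampling on a window of comparable length containing $I$. By Lemma~\ref{lem:good}(a), $\Pi_I$ preserves sizes.

\begin{lemma}\label{lem:null}
(a) Let $\Psi_I(h,B^1)$ have size $\eps^{1/2}r^{-3/2}$ in $I$, for $I$ in a family of scale $r$. Then $\sum_I(1-\Pi_I)\Psi_I\sim0$. If $R\lesssim r$, then also $\sum_I\Psi_I\sim0$.

(b) Let $\Psi_x$ have size $r^{-2}$ in a window of scale $r$ containing $x$, and let it be annihilated by the symmetrization of two or three consecutive increments at $x$. Then $\sum_x\Psi_x\sim0$.
\end{lemma}

\begin{proof}
Write $1-\Pi_I=(1-\Pi_I^h)+\Pi_I^h(1-\Pi_I^B)$. By the spectral gap and Lemma~\ref{lem:cone}, the first part gives a function $g$ with
\[
\|g\|_{-1}^2\lesssim r^2\cdot\eps r^{-3}\cdot\frac Rr\Big(\frac rR\Big)^{3/2}\le\eps^2R^{-1/2}.
\]
In (b), the same computation gives $r^{-4}R(r/R)^{3/2}\le\eps^2R^{-1/2}$.

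For the second part, (A2) allows us to couple $B^1$ with its resampling so that they agree unless the new bridge meets $B^2$. This forces $C_x^r$. By Lemma~\ref{lem:cone}, the resulting function has $L^2$ norm $O(\eps^{1/2}r^{-3/2}(r/R)^{3/2})$, as required of $\tilde g$. If $R\lesssim r$, the whole sum obeys that bound.
\end{proof}

\subsection{The lattice scale}
Let
\[
\ms d\phi(x)=\phi(x+1)+\phi(x-1)-2\phi(x)+\tfrac c2\big(\phi(x+1)-\phi(x-1)\big),
\]
with adjoint $\ms d^*$. A summation by parts in \eqref{eq:E} gives $E=\sum_xE_x$, where
\begin{multline*}
E_x=\nabla_xD+D\Big\{-\eps^2j_xz_x+\bar Z(x)(\ms de)_x+e_x(\bar Z''-c\bar Z'-\ms d^*\bar Z)(x)\\
+\frac{\eps^4}{12}z_x-\eps^2\int_x^{x+1}Q^2Z^2\Big\}.
\end{multline*}
We have $|\bar Z^{(j)}|\lesssim\eps^{j+1/2}\bar Z$ for $j\ge1$, so the third term in braces is $O(\eps^{9/2}z_x)$. With $u=u_x$ and $u'=u_{x+1}$, Taylor's formula gives
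\[
E_x=D\Big\{\eps^3z_x\phi_1+\eps^4z_x\big(\phi_2+\tfrac1{12}\big)+\eps^2z_x^2\big(\tfrac12(u'-u)^2-1\big)\Big\}+O\big(\eps^{9/2}z_xe^{-\ms Z/2}\big),
\]
\[
\phi_1=\tfrac12(u'-u)j_x,\qquad\phi_2=\tfrac16uu'(u^2+u'^2)-\tfrac14u^2u'^2+\tfrac\varrho6(u^3+u'^3).
\]
Let $\ms N_x$ be the part of $\eps^3z_x\phi_1D$ which is odd under the exchange at $x$. It has size $\eps^4$ at scale $r_0$. Since $\phi_1$ is odd, the even part is $-\frac12\eps^4z_x(u'-u)\phi_1D$, up to the same error as above. Now
\[
\EE\big[\phi_2+\tfrac1{12}-\tfrac12(u'-u)\phi_1\big]=\tfrac5{12}+\tfrac1{12}-\tfrac12=0 .
\]
So both polynomials which remain in $E_x-\ms N_x$ are centered. Summing over blocks of length $1/\eps$, and using \eqref{eq:z} and Lemma~\ref{lem:good}(d), we find that
\begin{equation}\label{eq:bottom}
\sum_{x\in J}(E_x-\ms N_x)\ \text{ has size }\eps^{7/2}\text{ in }I,
\end{equation}
for every subinterval $J$ of a window $I$ of scale $r_0$.

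The same computation applies when $Z$ is replaced by $e^{\eps B^1}$. The two versions of $\sum_x(E_x-\ms N_x)^\natural$ are $O(\eps^{7/2})$, and they differ negligibly unless some $N_x^{r_0}\cap C_x^{r_0}$ occurs. By Lemmas~\ref{lem:cone} and \ref{lem:null}(b), the two versions of $E$ are equivalent. \emph{From now on $Z=e^{\eps B^1}$.}

\subsection{Cuts and the box estimate}
We cut the line at points where $G$ is low, so that $D$ is insensitive to their neighbourhood. Let $\phi$ be smooth and decreasing, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$.

A \emph{cut} $\ms c$ of scale $r$ consists of $\Lambda^{10}$ integers, its \emph{candidates}, spaced $\Lambda^7r$ apart, together with weights. Put $\phi_p=\phi(G_p/(\Lambda^3\sqrt r))$. A \emph{left cut} has weights $\pi_p=\phi_p\prod_{\tilde p<p}(1-\phi_{\tilde p})$. A \emph{right cut} has the product over $\tilde p>p$ instead. Two observations will be used repeatedly.
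\begin{itemize}
\item If $\sum_p\pi_p<1$, then $\max G\ge\frac12\Lambda^3\sqrt r$ by Lemma~\ref{lem:good}(c), so $D$ and its derivatives are negligible. We may therefore insert $\sum_p\pi_p$ next to $D$.
\item If $\pi_p>0$, the $z_x$ with $|x-p|\le3r$ are negligible. We may therefore delete from $\ms Z$ the sites within $2r$ of $p$. Then $D$ depends on the \emph{buffers} $(p-r,p]$ and $(p,p+r]$ only through the total increments of $h$ and $B^1$ across each of them.
\end{itemize}

For distinct sites $x_1,\dots,x_m$, indexed cyclically, put
\[
\mc C(x_1,\dots,x_m)=\sum_i\zeta_{x_i}\zeta_{x_{i+1}}(\partial_{u_{x_i}}-\partial_{u_{x_{i+1}}}).
\]
This vector field preserves the product measure and the heights outside the hull of the sites. Let $A_{pp'}=\mc C(p+1,\dots,p')$ and $E_{pp'}=\sum_{p<x\le p'}E_x$, both extended antisymmetrically. For two cuts define
\[
E[\ms c,\ms c']=\sum_{p,p'}\pi_p\pi_{p'}E_{pp'},\qquad A[\ms c,\ms c']=\sum_{p,p'}A_{pp'}(\pi_p\pi_{p'}D),
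\]
and $\ms F[\ms c,\ms c']=E[\ms c,\ms c']-\eps A[\ms c,\ms c']$. Cuts which occur together have scale $r$ or $2r$. The hulls of their candidates lie in a window $I$ of scale $r$, at distance at least $10r$ from each other and from its ends.

\begin{lemma}\label{lem:box}
If $\ms c$ is a left cut and $\ms c'$ is a right cut to its right, then $\Pi_I\ms F[\ms c,\ms c']$ has size $\eps r^{-3/2}$ in $I$.
\end{lemma}

\begin{proof}
Fix $p<p'$. The weight $\pi_p\pi_{p'}$ depends only on heights outside $(p,p')$. So does the factor of $D$ coming from the sites outside. We keep these two factors implicit, and write $D$ for the remaining factor, after the deletions above. Let $\partial$ be the derivative under a common shift of the heights on which $D$ depends. Then $\partial D$ has size $1$.

A \emph{cell} is a unit interval, carrying the increments $u$ of $h$ and $\ms v$ of $B^1$. For polynomials $f_i,f'_j$ in $(u,\ms v)$, we let the monomial $\prod_i(f_i)_L\prod_j(f'_j)_R\,\partial^m$ stand for
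\[
\Pi_{[p,p']}\Big(\prod_if_i\prod_jf'_j\;\partial^mD\Big).
\]
Here the $f_i$ are evaluated at distinct cells of $(p,p+r]$, and the $f'_j$ at distinct cells of $(p'-r,p']$. The choice of the cells is immaterial. We give degree one to $\partial$, and to each polynomial which is centered when $\ms v$ is an independent standard Gaussian. Put $\ms s=u+\ms v$. There are three rules, which remain valid after multiplication by a monomial.
\begin{enumerate}
\item[(R1)] $\partial=(\ms v)_L-(\ms v)_R$, by Gaussian integration by parts.
\item[(R2)] A monomial of degree at least four which contains $\partial$ has size $r^{-3/2}$. Indeed, remove all but one $\partial$ by (R1). Then average the centered factors over disjoint parts of the buffers. Each average is $O(r^{-1/2})$.
\item[(R3)] $(f)_R=\sum_m(f\cdot(-\ms s)^m)_L\,\partial^m/m!$, where the Taylor remainders obey (R2). Indeed, moving the first cell to the last position preserves the law. It translates the rest of the path, and lowers it by the value of $\ms s$ in that cell.
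\end{enumerate}

The exchanges do not contribute to the average of $E_{pp'}$. Also $AD-A_{pp'}D=(\zeta_{p+1}\zeta_{p'}-\varrho^2)\partial D$. In Lemma~\ref{lem:lax}, $\partial_\beta$ acts as $(\ms v)_L$ and $-\partial_{\beta'}$ acts as $(\ms v)_R$. Hence $\eps^{-1}\Pi_{[p,p']}(E_{pp'}-\eps A_{pp'}D)$ equals
\[
\big\{(u)_L(u)_R+\varrho((u)_L+(u)_R)\big\}\partial-\tfrac13\big((\ms v)_L^3-(\ms v)_R^3\big)+\varrho\big((\ms v)_L^2-(\ms v)_R^2\big).
\]
By (R1), with $\ms t=u-\ms v$, this is
\begin{equation}\label{eq:alg}
\tfrac12\big\{(\ms s)_L(\ms t)_R+(\ms t)_L(\ms s)_R\big\}\partial+\varrho\big\{(\ms s)_L+(\ms s)_R\big\}\partial-\tfrac13\partial^3 .
\end{equation}
Let $\simeq$ denote equality up to size $r^{-3/2}$. Rule (R3) with $f=1$ and with $f=\ms s$ gives
\[
(\ms s)_L\partial\simeq\tfrac12(\ms s^2)_L\partial^2-\tfrac16(\ms s^3)_L\partial^3,\qquad
(\ms s)_R\partial\simeq(\ms s)_L\partial-(\ms s^2)_L\partial^2+\tfrac12(\ms s^3)_L\partial^3 .
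\]
Therefore
\[
\{(\ms s)_L+(\ms s)_R\}\partial\simeq\tfrac16(\ms s^3)_L\partial^3\simeq\partial^3/(3\varrho),
\]
and the last two terms of \eqref{eq:alg} cancel. Since $\ms{st}=u^2-\ms v^2$ is centered, (R3) allows us to replace $(\ms t)_R$ by $(\ms t)_L$ in the first term. That term becomes $(\ms t)_L\partial^3/(6\varrho)\simeq0$.
\end{proof}

\subsection{Triangles}
The terms $A[\ms c,\ms c']$ are not annihilated by $\Pi_I$, because the Hamiltonian flow does not preserve the multiset of the increments. We remove them with correctors.

\begin{lemma}\label{lem:tri}
Let $I$ range over a family of scale $r$, with cuts in each $I$. Then
\[
\sum_I\Pi_I\big(\ms F[\ms c,\ms c']+\ms F[\ms c',\ms c'']-\ms F[\ms c,\ms c'']\big)\sim0 .
\]
If $r=r_0$, then also $\sum_I\Pi_I\,\eps A[\ms c,\ms c']\sim0$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to three sites.} For $p<p'<p''$,
\begin{align*}
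A_{pp''}-A_{pp'}-A_{p'p''}&=\mc C(p+1,p',p'+1)+\mc C(p+1,p'+1,p''),\\
A_{pp'}&=\sum_{p+1<y<p'}\mc C(p+1,y,y+1).
\end{align*}
So we must treat terms $\eps\Pi_I\mc C(x_0,x_1,x_2)K$, where $x_0=p+1$ and $K$ is $D$ times a product of weights. Delete the sites near the chosen candidates. Then $K$ depends on each buffer only through its total increments. The term vanishes if $x_1$ lies in the buffer of $x_0$, so we exclude that case. Put
\[
\partial_i=\partial_{u_{x_i}}-\partial_{u_{x_0}},\qquad K^\sharp=\partial_1\partial_2(\partial_2-\partial_1)K .
\]
We can arrange that
\begin{equation}\label{eq:K}
K^\sharp\text{ and }\sum_z|\partial_{h_z}K^\sharp|\text{ have size }r^{-1},\qquad\partial_iK^\sharp\text{ has size }r^{-3/2},
\end{equation}
uniformly under changes $O(1)$ of the heights, and after summing over $y$ in the second case.

Indeed, a first derivative of $K$ in a bounded direction supported in $I$ has size $1$. A further derivative gains $\eps$ on $D$, and $r^{-1/2}$ on a weight. When $r=r_0$ this gives \eqref{eq:K}, since $\partial_2-\partial_1=-\partial_{h_y}$.

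In the first case we replace $K$ by $\Pi_I^BK$, which does not change the term. All three sites lie in buffers. As in (R1) and (R2), each further $\partial_i$ can be replaced by a difference of average slopes of $B^1$ over parts of the buffers, and so gains $r^{-1/2}$.

\emph{Step 2: making the sites adjacent.} For $p+3\le x\le p+r-1$, exchange the increments at $x_0,x_1,x_2$ with those at $x-1,x,x+1$ in the argument of $K$. Then antisymmetrize in $(u_{x-1},u_x,u_{x+1})$, and call the result $\chi_x$. With $\mc C_x=\mc C(x-1,x,x+1)$,
\[
\eps\Pi_I\mc C(x_0,x_1,x_2)K=\Pi_I\Psi,\qquad\Psi=\eps\operatorname{avg}_x\mc C_x\chi_x .
\]
The dependence of $\chi_x$ on these three increments is through the translation operator $\frac16\det(e^{u_{x-1+j}\partial_i})_{0\le i,j\le2}$, where $\partial_0=0$. By the Harish-Chandra--Itzykson--Zuber formula \cite{IZ}, $\chi_x$ is $\frac1{12}\Delta_x$ times an average of translates of $K^\sharp$. Here $\Delta_x$ is the Vandermonde determinant of the three increments, and the translations are linear in them. Thus
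\[
\mc C_x\chi_x=\tfrac1{12}(\mc C_x\Delta_x)K^\sharp+(\text{a term of size }r^{-3/2}).
\]
The polynomial $\mc C_x\Delta_x$ is centered. By Lemma~\ref{lem:good}(d), $\Psi$ has size $\eps r^{-3/2}$. So Lemma~\ref{lem:null}(a) allows us to replace $\Pi_I\Psi$ by $\Psi$.

\emph{Step 3: the corrector.} Let $\Pi_x$ symmetrize $(u_{x-1},u_x,u_{x+1})$. For a function $\chi_x$ which is antisymmetric in them,
\[
\Pi_xL\chi_x=\tfrac23\eps\,\mc C_x\chi_x .
\]
Indeed, every term of $L\chi_x$ is antisymmetric in two of the three increments, except the Hamiltonian terms of the two inner bonds. Each of these averages to $\frac13\eps\mc C_x\chi_x$. Hence, with $\bar\chi=\operatorname{avg}_x\chi_x$,
\[
\Psi=\tfrac32L\bar\chi-\tfrac32\operatorname{avg}_x(1-\Pi_x)L\chi_x .
\]
By \eqref{eq:K}, the last average consists of terms of size $r^{-2}$, to which Lemma~\ref{lem:null}(b) applies.

Finally let $\chi=\sum_I\EE_B\bar\chi^\natural$. By Lemma~\ref{lem:good}(c), only $O(1)$ windows contribute for given $(h,B)$. So $|\chi|+\sum_z|\nabla_z\chi|\lesssim r^{-1}\le\eps^2$. For given $(h,B)$, the gradient at $z$ is negligible off $N_z^r$. Lemma~\ref{lem:cone} then gives $\Dir(\chi)\lesssim r^{-2}(r/R)^{1/2}\le\eps R^{-1/2}$.
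\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:F}(c)}
Let $d=\Lambda^{18}r$ and $\ell=100d$. Let $\ms c_{r,j}$ be the left cut of scale $r$ whose first candidate is $j\ell+d$. Put $I_{r,j}=[(j-1)\ell,(j+2)\ell]$ and
\[
J_r=\sum_{|j\ell|\le3Y/4}\Pi_{I_{r,j}}\ms F[\ms c_{r,j},\ms c_{r,j+1}].
\]
We use the scales from $r_0$ up to $r_1\approx R/\Lambda^{C_0}$. If $C_0$ is large, the windows outside $[-Y/2,Y/2]$ contribute negligibly, by Lemma~\ref{lem:good}(b).

Given two left cuts in a window, we can add a right cut to the right of both. Lemmas~\ref{lem:box} and \ref{lem:tri} then give two consequences. First, $J_{r_1}\sim0$, by the last assertion of Lemma~\ref{lem:null}(a). Second, for nested windows $I\subset I'$ of scale $r$,
\begin{equation}\label{eq:enlarge}
\sum_I(\Pi_I-\Pi_{I'})\ms F[\ms c,\ms c']\sim0,
\end{equation}
because $\Pi_I-\Pi_{I'}=(1-\Pi_{I'})\Pi_I$.

By Lemma~\ref{lem:tri}, we may replace $\ms F[\ms c_{2r,j},\ms c_{2r,j+1}]$ in $J_{2r}$ by
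\[
\ms F[\ms c_{r,2j},\ms c_{r,2j+1}]+\ms F[\ms c_{r,2j+1},\ms c_{r,2j+2}]+\ms F[\ms c_{2r,j},\ms c_{r,2j}]-\ms F[\ms c_{2r,j+1},\ms c_{r,2j+2}].
\]
By \eqref{eq:enlarge}, the window $I_{2r,j}$ may be replaced by $I_{r,2j}$, $I_{r,2j+1}$, $I_{r,2j}$ and $I_{r,2j+2}$ in the four terms respectively. The last two then telescope, so $J_{2r}\sim J_r$. There are at most $\Lambda$ scales, hence $J_{r_0}\sim0$.

At the scale $r_0$, the second part of Lemma~\ref{lem:tri} gives
\[
E-J_{r_0}\sim\sum_j(1-\Pi_{I_{r_0,j}})E[\ms c_{r_0,j},\ms c_{r_0,j+1}].
\]
Split $E_x$ into $\ms N_x$ and $E_x-\ms N_x$. If $x$ is not a candidate, the weights are invariant under the exchange at $x$. The weighted term $\ms N_x$ is then annihilated by $\Pi_I$, and is covered by Lemma~\ref{lem:null}(b). By \eqref{eq:bottom}, all the other terms in a window add up to size $\eps^{7/2}\lesssim\eps^{1/2}r_0^{-3/2}$, and they are covered by Lemma~\ref{lem:null}(a). Hence $E\sim0$. \qed

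\end{document}
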